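\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm*}{Main Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\VV}{\mathbb V}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\fY}{\mathfrak Y}
\newcommand{\g}{\mathfrak g}\newcommand{\ep}{\varepsilon}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}\newcommand{\bO}{\mathbf O}
\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\End}{\operatorname{End}}
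\newcommand{\gr}{\operatorname{gr}}\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ai}{A_{\mathrm{inf}}}\newcommand{\Ac}{A_{\mathrm{cris}}}
\newcommand{\BdR}{B_{\mathrm{dR}}}

\title{Finiteness of split fibres in Calabi--Yau pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider one-parameter families of motives that have a point of maximally unipotent monodromy and whose monodromy group is not a symmetric power of $\mathrm{SL}_2$. We prove that all but finitely many fibres are absolutely simple, with no bound on the degree of the parameter. This applies to the hypergeometric motive of the Dwork pencil in every dimension at least three. It also gives the motivic form of the expected finiteness of rank two attractor points, for every such pencil of Calabi--Yau threefolds. The main new ingredient is a bound for the denominator of a splitting, obtained from integral $p$-adic Hodge theory, which takes the place of the Masser--W\"ustholz estimates.
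\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Legendre curve $y^2=x(x-1)(x-\lambda)$ acquires extra endomorphisms for infinitely many algebraic values of $\lambda$. Pencils of K3 surfaces behave in the same way. Davis, Dukes, Gomes Ribeiro, Orvis, Salerno, Sturman and Whitcher \cite{DDG}, continuing \cite{DKS}, decompose the $L$-functions of the Delsarte quartic pencils into hypergeometric pieces. The piece containing the holomorphic form is simple for a very general parameter. It breaks up further wherever the Picard number jumps, and such parameters are dense.

From dimension three onwards, one expects a decomposition of this kind to be final for all but finitely many parameters. The best known instance concerns Calabi--Yau threefolds with $h^{2,1}=1$. A \emph{rank two attractor point} is a parameter where $H^3$ has a rational summand of type $(3,0)+(0,3)$. Moore \cite{M} predicted that these points are rare. Examples were found in \cite{COES} by searching for persistent factorizations of zeta functions; see also \cite{CS}. Baldi, Klingler and Ullmo \cite{BKU} single out their finiteness as a prediction of the Zilber--Pink conjecture for variations of Hodge structure. The related question about fibres with complex multiplication goes back to Gukov and Vafa \cite{GV}.

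The theorems of \cite{BKU} concern Hodge loci of positive dimension. For points, Andr\'e \cite{A89} and Cadoret--Tamagawa \cite{CT} proved finiteness results in bounded degree. Papas \cite{P} and Urbanik \cite{U} extended Andr\'e's $G$-function method to bound heights polynomially in the degree, and Baldi--Binyamini--Urbanik \cite{BBU} showed that Hodge generic algebraic points are dense. For abelian varieties, one passes from height bounds to finiteness using the estimates of Masser and W\"ustholz \cite{MW}, as in the work of Daw and Orr \cite{DO}. Those estimates are unavailable here, since Calabi--Yau motives are in general not of abelian type.

We prove finiteness in unbounded degree. Let $K\subset\C$ be a number field and $\pi:X\to S$ a smooth projective family over a smooth geometrically connected curve over $K$. Let $\VV$ be a summand of rank $n$ of some $R^i\pi_*\Q$, cut out by a horizontal family of projectors that are motivated in the sense of \cite{A96}. Algebraic correspondences are motivated. We call $s\in S(\C)$ \emph{split} if $\VV_s$ has a non-scalar motivated endomorphism, that is, if the motive $\VV_s$ is not absolutely simple.

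\begin{mainthm*}
Suppose that
\begin{itemize}
\item[(a)] the monodromy of $\VV$ around some point at infinity is unipotent with a single Jordan block;
\item[(b)] the identity component $G$ of the Zariski closure of the monodromy group has rank at least two.
\end{itemize}
Then $S(\C)$ contains only finitely many split points.
\end{mainthm*}

Given (a) and $n\ge2$, condition (b) excludes only $G=\mathrm{Sym}^{n-1}\mathrm{SL}_2$. It cannot be dropped, as Table~\ref{table} shows.

\begin{table}[ht]
\caption{Pencils with a maximally unipotent point}\label{table}
\begin{tabular}{|l|c|c|c|}\hline
Pencil & Rank & $G$ & Split points\\\hline\hline
Legendre curves & 2 & $\mathrm{SL}_2$ & infinitely many\\
Dwork quartic surfaces & 3 & $\mathrm{SO}_3$ & infinitely many\\\hline
Threefolds with $h^{2,1}=1$ and a conifold point & 4 & $\mathrm{Sp}_4$ & finitely many\\
Dwork hypersurfaces of degree $n+1\geq5$ & $n$ & $\mathrm{Sp}_n$ or $\mathrm{SO}_n$ & finitely many\\\hline
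\end{tabular}
\end{table}

\begin{cor}\label{C:three}
Let $X\to S$ be a family of Calabi--Yau threefolds with $h^{2,1}=1$ over a number field, with a maximally unipotent point and with monodromy Zariski dense in $\mathrm{Sp}_4$. For all but finitely many $s\in S(\C)$, every algebraic cycle on $X_s\times X_s$ acts on $H^3(X_s,\Q)$ as a scalar. In particular, the Hodge conjecture for the varieties $X_s\times X_s$ implies that the family has finitely many rank two attractor points and finitely many CM points.
\end{cor}

\begin{cor}\label{C:dwork}
Let $n\ge4$, and let $X_\psi\subset\mathbb P^n$ be given by $\sum_{i=0}^n x_i^{n+1}=(n+1)\psi\prod_{i=0}^n x_i$. The hypergeometric motive
\[H\left(\tfrac1{n+1},\dots,\tfrac n{n+1};1,\dots,1\mid\psi^{-n-1}\right)\subset H^{n-1}(X_\psi)\]
is absolutely simple for all but finitely many $\psi\in\C$. In particular, for only finitely many $\psi$ does an algebraic cycle on $X_\psi$ have non-zero projection to it.
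\end{cor}

The theorem has three limitations. It concerns motivated endomorphisms, so its consequences for Hodge endomorphisms are conditional. It does not treat fibres that remain absolutely simple while their motivic Galois group shrinks. Finally, the proof is not effective.

To a split point we attach its degree $d$, its height $h$, and the denominator $D$ of its splitting with respect to integral cohomology. In essence, we prove that for every $\eta>0$
\[\log D\le\eta h+O_\eta(\log 2d),\qquad h=O(\log 2D),\qquad d=O_\eta(D^\eta).\]
Together these inequalities bound all three quantities.

The first inequality is the main challenge. Roughly, we show that when a large prime $p$ divides $D$, the splitting is compatible with the Hodge filtration at a \emph{second} point, $p$-adically close to the first. This forces the de Rham class of the splitting close to a formal subvariety of small dimension that does not depend on $p$. An auxiliary section, of the kind used in algebraization theorems \cite{Bost}, then gives the bound.

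The second challenge is that a height bound polynomial in $d$ is too weak for this argument. Using the determinant method of \cite{BP}, we show that only boundedly many conjugates of a split point lie very close to the maximally unipotent point. Bombieri's $G$-function inequality \cite{Bo} handles those conjugates. The third inequality comes from the Pila--Wilkie theorem \cite{PW}, as in the Pila--Zannier strategy.

In \S\ref{S:pencils} we normalize the family and attach a tensor to each split point. In \S\ref{S:PF} we prove the transcendence properties of the Picard--Fuchs equation that we need, and we construct the formal subvariety. The $p$-adic estimates are in \S\ref{S:padic} and the three inequalities are in \S\ref{S:points}. We combine them in \S\ref{S:proof}.

\section{Pencils and split fibres}\label{S:pencils}

\subsection{Motivated classes}
We use the following facts from \cite{A96}. A motivated class has compatible Betti, de Rham and \'etale realizations, and its Betti realization is a rational Hodge class. It is defined over a finite extension of any field of definition of the variety, and its Galois conjugates are motivated. Its realizations also correspond under the $p$-adic de Rham comparison, because that comparison respects products, duality and cycle classes \cite[\S3]{BS}.

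\subsection{Normalizations}
Let $V$ be a fibre of $\VV$, with the lattice $V_\Z$ induced by integral cohomology. The group $G$ is semisimple and contains a unipotent element with one Jordan block, so it is irreducible on $V_\C$. It preserves a polarization. By \cite[Theorem 11.6]{K88} and (b), it is $\mathrm{Sp}_n$ with $n\ge4$, or $\mathrm{SO}_n$ with $n\ge5$ odd, or $G_2$. Thus $\g=\operatorname{Lie}G$ is simple and has no outer automorphisms.

Let $\bar S$ be the smooth completion of $S$. We call the points of $\bar S\setminus S$ \emph{cusps}, and we write $o$ for the cusp in (a). By \cite{Sch}, the limit mixed Hodge structure at $o$ is of Hodge--Tate type with one-dimensional graded pieces. Hence the Hodge numbers of $\VV$ are $1,\dots,1$, and the Kodaira--Spencer map $\kappa=\gr_F\nabla$ has a single Jordan block near $o$.

We may enlarge $K$, pass to a finite cover of $S$, and delete finitely many points. We therefore assume the following.
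\begin{itemize}
\item[(N1)] The monodromy group lies in $G$, and $\pi_1^{\text{\'et}}(S)$ acts trivially on $V_\Z/15V_\Z$.
\item[(N2)] The cusps are $K$-rational, and $X$ extends to a semistable family over $\bar S$ \cite{KKMS}.
\item[(N3)] The map $\kappa$ has a single Jordan block at every point of $S$.
\end{itemize}
Let $\cV$ be the canonical extension to $\bar S$ of the de Rham bundle, and put
\[W=\End(V)^{\otimes2},\qquad \cW=\End(\cV)^{\otimes 2}.\]
We also assume that $\End\cV$ and $\cW$ are direct sums of absolutely irreducible connections over $K$. The hypotheses hold for every complex embedding of $K$, since they can be read from the \'etale and de Rham realizations.

Each Borel subgroup of $G$ fixes a unique complete flag in $V_\C$. Let $\Fl$ be the variety of these flags. The Hodge cocharacter normalizes $G$, so the Hodge filtration and its complex conjugate are opposite points of $\Fl$. By (N3), the Hodge cocharacter has weight one on every simple root. We denote it by $\rho^\vee$.

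\subsection{Splitting tensors}
A \emph{splitting tensor} is an element $\ep=\sum_j e_j\otimes e_j$ of $W_\C$, where the $e_j$ are the projectors of a non-trivial direct sum decomposition of $V_\C$. The image of $\ep:\End(V_\C)^\vee\to\End(V_\C)$ is the algebra $E=\bigoplus\C e_j$. An endomorphism of $V_\C$, acting on $W_\C$ as a derivation, therefore kills $\ep$ exactly when it commutes with every $e_j$. In particular,
\begin{equation}\label{E:nokill}
\text{$\ep$ is killed neither by $\g$ nor by an endomorphism with one Jordan block.}
\end{equation}

\begin{lemma}\label{L:flag}
Let $F$ be a complete flag. Then $\ep\in F^0W_\C$ if and only if $E$ preserves $F$.
\end{lemma}
\begin{proof}
Give $E$ the induced filtration. It has no non-zero nilpotents, so $F^1E=0$ and $F^0E^\vee=E^\vee$. If $\ep\in F^0$, then the isomorphism $\ep:E^\vee\to E$ is filtered, whence $E=F^0E$. The converse is clear.
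\end{proof}

In this situation each line of $\gr_FV_\C$ belongs to one $e_j$. This defines a partition $I$ of $\{1,\dots,n\}$. The image of $\ep$ in $\gr^0W_\C$ is a splitting tensor $\ep_I^0$ of $\gr_FV_\C$, and it depends only on $I$. If $E$ also preserves a flag $F'$ opposite to $F$, then $\ep$ is determined by $I,F,F'$, and we write $\ep=\ep_I(F,F')$.

Put $\Fl^\ep=\{F\in\Fl:\ep\in F^0\}$. Let $m_I$ be the number of negative roots of $G$ whose root vectors do not kill $\ep_I^0$.

\begin{lemma}\label{L:roots}
\begin{itemize}
\item[(a)] We have $m_I\ge\rk G\ge2$.
\item[(b)] The tensors $\ep_I(F,F')$ with $F,F'\in\Fl$ form a $G$-orbit of dimension $2m_I$. For fixed $F$ they form a closed subvariety of dimension $m_I$.
\item[(c)] At a point $F$ with partition $I$, the Zariski tangent space to $\Fl^\ep$ has codimension at least $m_I$ in $\g/F^0\g$. It does not contain $F^{-1}\g/F^0\g$.
\end{itemize}
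\end{lemma}
\begin{proof}
The stabilizer $\mathfrak h$ of $\ep_I(F,F')$ contains the Cartan subalgebra fixing $F$ and $F'$, and its set of roots is symmetric. This gives (b), since orbits of unipotent groups are closed. Write $\g=\mathfrak h\oplus\mathfrak m$, with $\mathfrak m$ a sum of root spaces. The centralizer of $\mathfrak m$ in $\mathfrak h$ is a proper ideal of $\g$, hence zero. So the roots in $\mathfrak m$ span, which is (a). The leading graded term of a tangent vector to $\Fl^\ep$ kills $\ep_I^0$. This gives (c), because $\gr^{-1}\g$ contains an element with one Jordan block.
\end{proof}

\subsection{The invariants of a split point}
If $s\in S(\C)$ is transcendental, a motivated endomorphism of $\VV_s$ commutes with an open subgroup of the geometric monodromy and is scalar. So split points are algebraic.

Let $s$ be split. Since the Hodge numbers are one, the motivated endomorphisms of $\VV_s$ form a commutative semisimple $\Q$-algebra. Let $\ep_s$ be the tensor dual to its trace form. It is a motivated splitting tensor. Being canonical, it is defined over $K(s)$. In Betti cohomology it equals $\ep_I(F_s,\bar F_s)$, for a partition $I$ that is symmetric under reversal of $\{1,\dots,n\}$.

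Let $D(s)$ be the least positive integer with $D(s)\ep_s\in W_\Z$. The \'etale and de Rham realizations show that $D(s)$ and $I$ are the same for all conjugates of $s$. Put $d(s)=[K(s):K]$. Let $h\ge1$ be an absolute logarithmic Weil height on $\bar S$ for the ample divisor $(o)$.

Below, $C$ denotes constants independent of $s$, which may change from line to line.

\section{Picard--Fuchs equations}\label{S:PF}

\subsection{Transcendence of periods}
Let $g(t):V_\C\to\cV_t$ be the period isomorphism. The connection is regular, so the Zariski closure of any germ of its graph is a $G$-torsor over $S$, the \emph{period torsor}. Since $G$ is connected, the germ remains dense in this torsor after pullback to a finite cover of $S$. We refer to this fact as \emph{density}.

\begin{theorem}[Ax--Schanuel, {\cite[Theorem A]{BCFN}}]\label{T:AS}
Consider an algebraic flat principal connection whose Galois group is the full structure group $H$, with $H$ semisimple. Let $\gamma$ be an irreducible analytic germ in a horizontal leaf. If its Zariski closure has dimension less than $\dim\gamma+\dim H$, then $\gamma$ lies over a subvariety of the base on which the Galois group is smaller than $H$.
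\end{theorem}

Let $S'$ be either $S_\C$ with the variation $\VV$, or the complex conjugate curve with the conjugate variation.

\begin{lemma}\label{L:two}
Let $\gamma$ be a germ of complex curve in $S\times S'$, with both projections non-constant. Then one of the following holds.
\begin{itemize}
\item[(i)] The lift of $\gamma$ to the product of the period torsors has Zariski closure of codimension at most one.
\item[(ii)] The germ $\gamma$ is algebraic, and there is $c\in\mathrm{GL}(V)\cap\C^\times G(\C)$ such that the two Hodge flags in $V_\C$ satisfy $F'=cF$ along $\gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that (i) fails. By Theorem~\ref{T:AS}, $\gamma$ lies in an algebraic curve whose algebraic monodromy group is smaller than $G\times G$. By Goursat's lemma its Lie algebra is the graph of an automorphism of $\g$, necessarily inner. The two rational local systems thus become isomorphic on a finite cover, by some $c\in\mathrm{GL}(V)\cap\C^\times G(\C)$. The space of homomorphisms between them is a line. By the theorem of the fixed part \cite{Sch}, $c$ respects the Hodge flags.
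\end{proof}

Fix a symmetric partition $I$. Let $\beta(t)=\ep_I(F_t,\bar F_t)$, a real analytic map from the universal cover of $S(\C)$ to $W_\R$. Let $N$ be the logarithm of the monodromy around $o$.

\begin{lemma}\label{L:arc}
The image under $\beta$ of a real analytic arc lies in no algebraic curve of $W_\C$, and in no algebraic surface stable under $\exp(\C N)$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the Zariski closure of the image. Complexify the arc and apply Lemma~\ref{L:two}. In case (i), the pairs $(F,\bar F)$ have closure of codimension at most one in $\Fl\times\Fl$. So $\dim\Gamma\ge2m_I-1\ge3$.

In case (ii), $\bar F=cF$ along the arc, so $c$ is not scalar. Conjugating gives $c^2F=F$, so $c^2$ is scalar by density. Also by density, $\Gamma$ is the closure of the image of $F\mapsto\ep_I(F,cF)$. Lemma~\ref{L:roots}(c) bounds the fibres of this map and gives $\dim\Gamma\ge m_I\ge2$.

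Suppose that $\dim\Gamma=2$. Then $m_I=\rk G=2$. Hence $\g_\C=\mathfrak{so}_5$, and the stabilizer of $\ep_I(F,cF)$ is the algebra $\mathfrak{so}_4$ fixing a non-isotropic line in $\C^5$. Since $c$ exchanges $F$ and $cF$ and $I$ is symmetric, $c$ fixes the tensor and therefore the line. By irreducibility of $\Gamma$, all these lines lie in one eigenspace of the involution $c$. They span that eigenspace, because the centralizer of $c$ preserves $\Gamma$ and is irreducible on it. If $\Gamma$ were stable under $\exp(\C N)$, then $N$ would preserve this proper non-degenerate subspace and its orthogonal complement. But $N$ has one Jordan block on $\C^5$.
\end{proof}

The next lemma says that the periods contain no long geometric progression. It is false for symmetric powers of $\mathrm{SL}_2$. Let $\partial$ be a non-zero derivation of $K(S)$ over $K$.

\begin{lemma}\label{L:progression}
Let $\lambda$ span the last non-zero step $F^J$ of an irreducible summand of $\cW^\vee$, where $J\ge1$. Let $\mathsf L\in K(S)[\partial]$ be its minimal annihilator. If $a,\chi$ lie in a differential field extension of $K(S)$ and $\mathsf L(a^J\chi^i)=0$ for $0\le i\le J$, then $a\,\partial\chi=0$.
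\end{lemma}
\begin{proof}
Enlarge the field so that its constants are algebraically closed and it contains a horizontal point $g$ of the period torsor. The solutions of $\mathsf L$ are the elements $\langle\lambda,gw\rangle$ with $w$ constant. By density, $g^{-1}F$ is a generic point of $\Fl$ over the constants. The solutions are thus the values, at that point, of sections of the line bundle on $\Fl$ attached to the highest weight $\nu$ of the summand. We have $\langle\nu,\rho^\vee\rangle=J$.

Suppose that $a\,\partial\chi\ne0$. Then $\chi$ is a non-constant rational function on $\Fl$, and $\chi^J$ is a quotient of two sections. The polar divisor of $\chi$ corresponds to a dominant weight $\nu'\neq0$ such that $\nu-J\nu'$ is dominant. Hence $\langle\nu',\rho^\vee\rangle\le1$. But every non-zero dominant weight of type $B_r$, $C_r$ ($r\ge2$) or $G_2$ has $\langle\nu',\rho^\vee\rangle\ge3/2$.
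\end{proof}

\subsection{Solutions at the cusps}\label{SS:charts}
Let $-N_b$ be the residue of $\cV$ at a cusp $b$; it is nilpotent. We call $b$ \emph{essential} if $N_b\ne0$. Cover $\bar S$ by finitely many affine charts $U$, each containing at most one cusp. Give each chart an \'etale coordinate $z$ that vanishes at the cusp, if there is one, and nowhere else. Put $\partial=z\,d/dz$ if $U$ contains an essential cusp, and $\partial=d/dz$ otherwise.

On each chart, choose frames of $\cV$ and $\cW$ adapted to the Hodge filtration. We take the frame of $\cW$ to be adapted to its irreducible decomposition as well. This is possible because $\rho^\vee$ preserves each summand.

At $b$ there is a fundamental matrix of horizontal sections $Y_b(z)\exp(N_b\log z)$, with $Y_b\in\mathrm{GL}_n(K[[z]])$ and $Y_b(0)=1$. The entries of $Y_b$ are $G$-functions \cite[Chapter V]{A89}. The matrix
\[N_b(z)=Y_b(z)N_bY_b(z)^{-1}\]
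is a horizontal section of $\End\cV$. The recursion for $Y_b^{\pm1}$ inverts only the operators $j\pm\operatorname{ad}N_b$. So for almost all $p$, the $j$th coefficient of $N_b(z)$ has $p$-adic absolute value at most $p^{2nj/(p-1)}$.

\subsection{A formal subvariety}\label{SS:formal}
The de Rham tensors $\ep_I(F_t,F')$ form a closed subvariety $\mathcal A_I$ of $\cW|_S$. They all have the same image in $\gr^0\cW$, so $\mathcal A_I$ embeds in the bundle $\mathbb P(\cW)$ of lines. Each split point $s$ with partition $I$ gives a point $x_s\in\mathcal A_I$.

Let $Z\subset\mathcal A_I$ be a geometrically irreducible closed subvariety that dominates $S$. We enlarge $K$ so that $Z$ is defined over $K$. Put $r=\dim Z$, and let $\bar Z$ be the closure of $Z$ in $\mathbb P(\cW)$. Let $\cL$ be an ample twist of $\cO(1)$ by a line bundle on $\bar S$.

Blow up $\bar S\times\bar S$ at $(b,b)$ for each essential cusp $b$. Let $\mathfrak D$ be the completion along the strict transform of the diagonal. Over a chart it is $\operatorname{Spf}\cO(U)[[u]]$, with projections $t$ and $t'=\exp(u\partial)t$. The connection identifies $\cV_t$ with $\cV_{t'}$ on $\mathfrak D$. So $\cV_t$ carries two flags: its own Hodge flag $F$, and the flag $F'$ transported from $t'$.

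Let $\fY\to\bar Z$ be the disjoint union of the following formal schemes, each with an ideal of definition $\mathcal J$.
\begin{itemize}
\item $\fY_0$ is the union of the fibres of $\bar Z$ over the cusps, with $\mathcal J=0$.
\item For essential $b$, $\fY_b$ is the locus of lines $[v]$ with $N_b(z)v=0$, in the completion of $\bar Z$ along the fibre over $b$. Here $\mathcal J=(z)$.
\item $\fY_1$ is obtained from the locus in $\bar Z\times_{\bar S}\mathfrak D$ where $v\in F'^{\,0}$, by saturating its ideal with respect to the ideal of $\{F'=F\}\cup(\bar Z\setminus Z)$. Here $\mathcal J=(u)$.
\end{itemize}

\begin{prop}\label{P:dim}
The local rings of $\fY$ have dimension less than $r$.
\end{prop}
\begin{proof}
This is clear for $\fY_0$. The other equations converge over $\C$, so we may work with analytic germs.

Suppose that $\fY_b$ has dimension $r$. Then $N_b(z)\ep=0$ on an analytic open subset of $Z$. Choose an algebraic multisection $\ep(t)$ of $Z\to S$ meeting that subset. By density, $\ep(t)$ is killed by all $G$-conjugates of $N_b(z)$. These span $\g$, contradicting \eqref{E:nokill}.

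Suppose that a component of $\fY_1$ has dimension at least $r$. At its general point $\ep\in Z$ and $F'\ne F$. By density, a fixed $\ep$ cannot be compatible with $F'$ for all $t'$. So near a general point the component maps isomorphically to an open subset of $Z$, on which $t'$ is a holomorphic function.

First assume that $dt\wedge dt'\neq0$. For fixed $t$, the flags $F'$ are Zariski dense, and so in general opposite to $F$. Then $\ep=\ep_I(F,F')$ is a function of $(t,t')$, which gives $r=2$. But the same density gives $\dim Z_t\ge m_I$, so $r\ge3$.

Now assume that $t'$ is a function of $t$, and choose an algebraic multisection $\ep(t)$ as before. Then $F'\in\Fl^{\ep(t)}$. By Lemma~\ref{L:roots}, this is an algebraic condition of codimension at least two on $(t,F')$. Density shows that $t'$ is not constant, and case (i) of Lemma~\ref{L:two} is excluded. Hence $F'=g(t)cg(t)^{-1}F$. By density again, $\Fl^{\ep(t)}$ contains $c'F$ for every conjugate $c'$ of $g(t)cg(t)^{-1}$.

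The closure of the set of these flags is irreducible and stable under the Borel subgroup of $F$, so it is a Schubert variety. By Lemma~\ref{L:roots}(c), it misses the Schubert curve of some simple root. It therefore lies in the orbit of $F$ under a proper parabolic subgroup containing that Borel. Modulo scalars, this parabolic contains the whole conjugacy class of $c$. Since $\g$ is simple, $c$ is scalar and $F'=F$, a contradiction.
\end{proof}

We say that a section on $\bar Z$ \emph{vanishes to order $k$ on $\fY$} if its pullback is zero modulo $\mathcal J^k$.

\begin{cor}\label{C:aux}
For every integer $q\ge1$ there are $M\ge1$ and a non-zero $P\in H^0(\bar Z,\cL^M)$ vanishing to order $qM$ on $\fY$.
\end{cor}
\begin{proof}
The number of linear conditions is at most $\sum_{j\le qM}h^0(\mathcal J^j/\mathcal J^{j+1}\otimes\cL^M)$. For large $M$, this is $h^0$ of the $M$th power of $\cO(q)\otimes\cL$ on the projective completion of the normal cone of $\mathcal J$. That scheme is projective of dimension less than $r$. So there are $O(M^{r-1})$ conditions, while $h^0(\bar Z,\cL^M)\gg M^r$.
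\end{proof}

\section{Periods over $p$-adic fields}\label{S:padic}

We spread out all the preceding data over the ring of integers of $K$ with finitely many primes inverted. We use Fontaine's rings $\Ai\subset\Ac\subset\BdR^+$. Let $\xi$ generate the kernel of $\Ai\to\cO_{\C_p}$. For $x\in\cO_{\C_p}$, let $[x^\flat]$ be the Teichm\"uller lift of a compatible system of $p$-power roots of $x$. Put $\mu=[(1,\zeta_p,\zeta_{p^2},\dots)]-1$. Modulo $\xi$, the element $\mu/\xi$ is a unit times $\zeta_p-1$.

\subsection{The horizontal section}
Let $s$ be split, fix an embedding $\bar\Q\subset\C_p$, and put $v=D(s)\ep_s$. Let $T=W_\Z\otimes\Z_p$ be the \'etale lattice at $s$. Then $v\in T$, and $v$ is primitive in $T$ if $p\mid D(s)$.

In a chart, $s$ has two lifts to $\BdR^+$. The first comes from $\bar\Q_p\subset\BdR^+$ and is again denoted by $s$. The second, $\tilde s$, has coordinate $[z(s)^\flat]$. We have $s=\exp(u_s\partial)\tilde s$ with $u_s\in\xi\BdR^+$. Let $\tilde v$ be the transport of $v$ from $s$ to $\tilde s$. For a section $\lambda$ of $\cW^\vee$, define
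\[g_\lambda(u)=\sum_{k\ge0}\langle\nabla_\partial^k\lambda,\tilde v\rangle\frac{u^k}{k!}=\sum_{k\ge0}\langle\nabla_\partial^k\lambda,v\rangle\frac{(u-u_s)^k}{k!}\in\BdR^+[[u]].\]
The map $\lambda\mapsto g_\lambda$ commutes with differential operators, where functions act through their Taylor series at $\tilde s$ and $\partial$ acts as $d/du$. By Griffiths transversality, for $\lambda\in F^j\cW^\vee$ and $j\ge0$,
\begin{equation}\label{E:order}
g_\lambda=\frac{D(s)}{j!}\langle\kappa^j\lambda,\ep_I^0\rangle(u-u_s)^j+O\big((u-u_s)^{j+1}\big).
\end{equation}

Let $(w_l)$ be the frame of $\cW$, with $w_l$ of Hodge degree $-j_l$, and let $(\lambda_l)$ be the dual frame. Note that $|j_l|<2n$. The de Rham comparison is filtered, and so is transport after tensoring with $\BdR$. Hence the vectors $\xi^{j_l}w_l(\tilde s)$ form a basis of $T\otimes\BdR^+$, and
\begin{equation}\label{E:expand}
v=\sum_l\frac{g_{\lambda_l}(0)}{\xi^{j_l}}\cdot\xi^{j_l}w_l(\tilde s).
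\end{equation}

\subsection{A fixed prime}

\begin{theorem}[{\cite[Theorem 8.8]{Sc}, \cite[Theorem 1.7 and \S2.3]{DLLZ}}]\label{T:DLLZ}
Over a $p$-adic completion of $K$, the filtered bundle $\cW$ is $D_{\mathrm{dR},\log}$ of the corresponding $p$-adic local system. Thus sections of $F^j\cW$ are sections of the local system tensored with $\mathrm{Fil}^j\cO\mathbb B_{\mathrm{dR},\log}$. On a log affinoid perfectoid cover of a toric chart with coordinate $z$,
\[\mathrm{Fil}^0\cO\mathbb B_{\mathrm{dR},\log}/\mathrm{Fil}^k=(\mathbb B_{\mathrm{dR}}^+/\xi^k)[u/\xi],\qquad u=\log(z/[z^\flat]).\]
\end{theorem}

The same holds for $\cW^\vee$. At a point of $S$ this comparison specializes to the de Rham comparison of the fibre; see \cite[\S3]{BS}.

\begin{prop}\label{P:fixed}
For every prime $p$ there is $C_p$ such that, for all split $s$, the de Rham norm of $v$ is at most $C_p$ and
\[\operatorname{ord}_pD(s)\le C_p\log 2d(s).\]
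\end{prop}
\begin{proof}
Cover the rigid analytic curve $\bar S$ by finitely many toric charts with adapted frames. The formulas above hold on these charts, with $\partial=z\,d/dz$. On each chart take a cover as in Theorem~\ref{T:DLLZ} that trivializes the local system. The sections $\xi^{j_l}w_l$ and $\xi^{-j_l}\lambda_l$ lie in $\mathrm{Fil}^0$. Modulo $\mathrm{Fil}^{2n}$, their constant terms in $u/\xi$ have coordinates in $p^{-C}\mathbb A_{\mathrm{inf}}$ for some $C$.

Specialize at a point above $s$. Then $g_{\lambda_l}(0)/\xi^{j_l}$ and the coordinates of $\xi^{j_l}w_l(\tilde s)$ lie in $p^{-C}\Ai+\xi^{2n}\BdR^+$. For $j_l\le0$ we divide by $\xi^{-j_l}$, using $\Ai\cap\xi\BdR^+=\xi\Ai$, and reduce modulo $\xi$. This bounds $\langle\lambda_l,v\rangle$. For $j_l>0$ that pairing is zero, so the first assertion follows.

Suppose that $p\mid D(s)$, and let $c$ be the reduction of $u_s/\xi$. Reducing \eqref{E:expand} modulo $\xi$ and using \eqref{E:order} gives
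\[1\le C\,|D(s)|_p\max(1,|c|_p)^{2n}.\]
It remains to bound $c$. Let $L$ be the completion of $K(s)$, and let $Q$ be the Eisenstein polynomial of a uniformizer $\varpi$. We have $Q([\varpi^\flat])\in\xi\Ai$ and
\[Q([\varpi^\flat])\equiv Q'(\varpi)([\varpi^\flat]-\varpi)\pmod{\xi^2}.\]
Writing $x\in\cO_L$ as a polynomial in $\varpi$, we deduce that $(x-[x^\flat])/\xi$ reduces into $Q'(\varpi)^{-1}\cO_{\C_p}$. The reduction of $\xi^{-1}\log(x/[x^\flat])$ is additive in $x$ modulo $\cO_{\C_p}$, and $z(s)$ is a unit times a power of $\varpi$. Hence $|c|_p\le p|Q'(\varpi)|_p^{-1}\le p^2[L:\Q_p]$, by the standard bound for the different.
\end{proof}

\subsection{Integral comparison}

\begin{theorem}[{\cite[\S\S1.2--1.3 and \S\S5--8]{CK}}]\label{T:CK}
Let a smooth proper variety over a $p$-adic field have a proper model over $\cO_{\C_p}$ that is \'etale locally smooth over $t_0\cdots t_k=\varpi$, with $\varpi\neq0$. Suppose that its logarithmic de Rham cohomology is torsion free. Then each $H^i_{\Ai}$ is a finite free Breuil--Kisin--Fargues module, and it corresponds under Fargues' equivalence \cite[Theorem 4.28]{BMS} to the pair $(H^i_{\text{\'et}}(\Z_p),H^i_{\mathrm{dR}}\otimes\BdR^+)$. Moreover, $H^i_{\Ai}\otimes\Ac$ is the logarithmic crystalline cohomology of the reduction modulo $p$, compatibly with the comparison over $\BdR^+$.
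\end{theorem}

For almost all $p$, this applies to every fibre $X_s$, by (N2). Choose a chart of \S\ref{SS:charts} whose integral model contains $s$. The pullback of the semistable family along $\tilde s$ is a logarithmically smooth lift to $\Ac$, so it computes the crystalline cohomology. Over $\BdR^+$, the cohomologies of the lifts $s$ and $\tilde s$ are identified by Gauss--Manin transport.

Now apply the projector defining $\VV$, which is integral for large $p$, and pass to $W$. The vector $v$ defines a morphism of pairs from the unit object. The de Rham lattice lies in $\xi^{-2n}T\otimes\BdR^+$, and this larger lattice corresponds to the module $\mu^{-2n}T\otimes\Ai$. Functoriality of Fargues' equivalence gives
\begin{equation}\label{E:integral}
\tilde v\in\bigoplus_l\Ac\,w_l(\tilde s),\qquad \mu^{2n}w_l(\tilde s)\in T\otimes\Ac.
\end{equation}
In particular, the de Rham norm of $v$ is at most $1$.

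\begin{lemma}\label{L:cusp}
For almost all $p$, if $s$ reduces to a cusp $b$, then $N_b(z(s))v=0$.
\end{lemma}
\begin{proof}
The Gauss--Manin connection has a Frobenius structure. By Dwork's trick, $Y_b^{\pm1}$ therefore converges on the open unit disc, so $Y_b([z^\flat])^{\pm1}$ has entries in $B_{\mathrm{cris}}^+$, where $z=z(s)$. By \eqref{E:integral}, the vector
\[Y_b([z^\flat])^{-1}\tilde v=\exp\big(N_b\log([z^\flat]/z)\big)\,Y_b(z)^{-1}v\]
has coordinates in $B_{\mathrm{cris}}$. The vector $Y_b(z)^{-1}v$ has coordinates in a finite extension $L$ of $\Q_p$. As $|z|_p<1$, the element $\log([z^\flat]/z)$ is transcendental over $L\cdot B_{\mathrm{cris}}$ \cite[Th\'eor\`eme 4.2.4]{F}. So $N_b$ kills $Y_b(z)^{-1}v$.
\end{proof}

\subsection{Large primes, step by step}
We keep the notation of \S\ref{SS:formal}. The norms on $\cL$ are those given by the integral model.

\begin{prop}\label{P:large}
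There is $\delta>0$ with the following property. Let $P\in H^0(\bar Z,\cL^M)$ vanish to order $k\ge1$ on $\fY$. For almost all $p$, every split $s$ with $x_s\in Z$ satisfies, under every embedding into $\C_p$,
\[\|P(x_s)\|_p\le|D(s)|_p^{\delta k/2}.\]
\end{prop}

The proof has four steps. Step 3 produces a constant $A$ depending only on the family, and we take $\delta=1/(4nA)$.

\subsubsection{Step 1: Passing to a limit}
Suppose that there are counterexamples $(s_i,p_i)$ with $p_i\to\infty$. Since $\|P\|_p\le1$ for large $p$, we may assume that $p_i\mid D(s_i)$. We may also assume that all $s_i$ use the same chart. Rescale the absolute value on $\C_{p_i}$ so that $|D(s_i)|=1/2$. Then $|p_i|\ge1/2$, and so $|p_i|^{1/(p_i-1)}\to1$.

Fix a non-principal ultrafilter, and let $\bC$ be the ultraproduct of the fields $\C_{p_i}$. Let $|\cdot|:\bC\to[0,\infty]$ be the limit of the absolute values, and let $\bO=\{|x|\le1\}$. This is a valuation ring containing $K$. Let
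\[\bC^*=\{|x|<\infty\}/\{|x|=0\},\]
a complete algebraically closed valued field, with valuation ring $\bO^*$. We drop the index $i$ to denote limits. Thus $|D|=1/2$, and the points $x_{s_i}$ give $x\in\bar Z(\bO^*)$ above $s\in\bar S(\bO^*)$. By assumption, $|P(x)|\ge|D|^{\delta k/2}$.

Put $\rho=|D|^\delta$. We will reach a contradiction by showing that
\begin{equation}\label{E:goal}
\text{$x$ lifts to an $\bO^*$-point of $\fY$ at which $|\mathcal J|\le\rho$,}
\end{equation}
since this gives $|P(x)|\le|D|^{\delta k}$.

If $s$ is a cusp, then $x$ lies on $\fY_0$. Next suppose that the chart contains an essential cusp $b$ and that $|z(s)|\le\rho$. The bound on the coefficients of $N_b(z)$ in \S\ref{SS:charts} lets us pass to the limit in Lemma~\ref{L:cusp}, so $x$ lies on $\fY_b$. From now on we exclude these two cases. The image of $v$ in $\gr^0\cW$ is $D\ep_I^0\ne0$, so $x=[v]$ lies in $Z(\bC^*)$.

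We also need limits of the period rings. Let $\bB$ be the inverse limit over $j$ of the ultraproducts of the rings $\BdR^+/\xi^j$. It is a complete discrete valuation ring with uniformizer $\xi$ and residue field $\bC$. Let $\bA\subset\bB$ consist of the elements that, modulo each $\xi^j$, are represented by a sequence in $[\varpi_i^\flat]^{-1}\Ai$ with $|\varpi_i|\to1$. This is a closed subring, and
\[\bA\cap\xi\bB=\xi\bA,\qquad\bA/\xi\bA=\bO.\]
So $\bA$ is local and $\xi$-adically complete, and $\bA[1/\xi]\cap\bB=\bA$. The element $\mu/\xi$ is a unit of $\bA$. Sequences in $\Ac$ give elements of $\bA$, because $\Ac$ and $\Ai$ have the same image in $\BdR^+/\xi^j$ when $j\le p$.

\subsubsection{Step 2: Extracting a root}
By \eqref{E:integral}, every $g_\lambda$ lies in $\bA[[u]]$. The coefficients in \eqref{E:expand}, and the coordinates of the basis vectors there, lie in $\bA[1/\xi]\cap\bB=\bA$. Since $v$ is primitive, one of the coefficients is a unit. Call it $g_\lambda(0)/\xi^m$, where $\lambda=\lambda_l$ and $m=j_l$. For $j_l<0$ the coefficient is divisible by $\xi$, and for $j_l=0$ its reduction is divisible by $D$. Hence $1\le m<2n$.

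By \eqref{E:order}, $g_\lambda$ is divisible by $(u-u_s)^m$ in $\bB[[u]]$. The quotient is a unit, since $u_s\in\xi\bB$ and $g_\lambda(0)/\xi^m$ is a unit. So
\[g_\lambda=f^m\]
for a generator $f$ of the ideal $(u-u_s)$ of $\bB[[u]]$.

We claim that $f\in\bA[[u]]$. Filter both power series rings by powers of $(\xi,u)$. The graded rings are $\bO[\xi,u]\subset\bC[\xi,u]$. Let $f_1$ be the linear form of $f$. Then $f_1^m$ is integral, with unit coefficient of $\xi^m$. By Gauss's lemma, $f_1$ is integral, with unit coefficient of $\xi$.

Suppose that $f\equiv f_*$ modulo $(\xi,u)^j$, where $f_*\in\bA[[u]]$ and $j\ge2$. The form of degree $m+j-1$ of $g_\lambda-f_*^m$ is $mf_1^{m-1}$ times the form of degree $j$ of $f-f_*$. By Gauss's lemma the latter form is integral, so we can improve $f_*$. This proves the claim.

The same induction shows that $\bA[[u]]\cap f^j\bB[[u]]=f^j\bA[[u]]$. Therefore
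\begin{equation}\label{E:divide}
g_{\lambda'}\in f^j\bA[[u]]\qquad\text{for }\lambda'\in F^j\cW^\vee,\ j\ge0.
\end{equation}
Let $\varphi=\sum_{j\ge1}\varphi_ju^j\in\bO^*[[u]]$ be the image of $f$, and put $|\varphi|_\rho=\max_j|\varphi_j|\rho^j$. The images of the $g_{\lambda'}$ in $\bO^*[[u]]$ are the coordinates of the horizontal section through $v$. If $\varphi_1$ were zero, then \eqref{E:divide} with $j=1$ would show that $\kappa(s)$ kills $\ep_I^0$. So $\varphi_1\ne0$, by (N3) and \eqref{E:nokill}.

\subsubsection{Step 3: Bounding the root from below}
We show that
\begin{equation}\label{E:lower}
|\varphi|_\rho\ge\rho^A.
\end{equation}
Let $\lambda_{\mathrm{top}}$ span the last step $F^J$ of the irreducible summand containing $\lambda$. We choose a non-zero operator $\mathsf L\in\cO(U)[\partial]$ as follows. If $m=J$, it is the minimal annihilator of $\lambda$, with denominators cleared. If $m<J$, it is a function such that $\mathsf L\lambda\in\cO(U)[\partial]\lambda_{\mathrm{top}}$, which exists by irreducibility.

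In either case, the equations $\mathsf L(a^m\chi^i)=0$ for $0\le i\le m$ imply $a\,\partial\chi=0$ in every differential field. This is Lemma~\ref{L:progression} if $m=J$, and it is trivial otherwise. By the differential Nullstellensatz there are $e\ge1$ and $0\ne\Delta\in\cO(U)$ such that
\begin{equation}\label{E:null}
\Delta\,(a\,\partial\chi)^e\text{ lies in the differential ideal of $\cO(U)\{a,\chi\}$ generated by the }\mathsf L(a^m\chi^i).
\end{equation}
These data depend only on the chart and on $l$.

Choose $\varrho\in\bA$ whose reduction has absolute value $\rho$, and substitute $u=\varrho y$. Let $\gamma\in\bA$ lift a coefficient of $f(\varrho y)\bmod\xi$ of largest absolute value. Then $0<|\gamma|=|\varphi|_\rho<1$, and we can write
\[f(\varrho y)=a\cdot(\xi+\gamma\chi),\qquad a\in\bA[[y]]^\times,\quad\chi\in y\bA[[y]],\]
where $\chi$ has a unit coefficient. Let $\mathfrak b=(\xi,\gamma)\subset\bA[[y]]$. This ideal is generated by a regular sequence, so $\mathfrak b^m/\mathfrak b^{m+1}$ is free over $(\bO/\gamma)[[y]]$ on the monomials $\xi^{m-i}\gamma^i$. The coordinates of $f^m$ in this basis are $\binom mi a^m\chi^i$.

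Since $\partial=\varrho^{-1}d/dy$, a bounded power $\varrho^C$ makes $\mathsf L$ an $\bA$-linear operator on $\bA[[y]]$. After increasing $C$, we have $\varrho^C\mathsf L(f^m)\in\mathfrak b^{m+1}$. Indeed, this element is zero if $m=J$. If $m<J$, it is a combination of derivatives of $g_{\lambda_{\mathrm{top}}}$, which lies in $\mathfrak b^J$ by \eqref{E:divide}. Comparing coordinates gives $\varrho^C\mathsf L(a^m\chi^i)\in\mathfrak b$ for all $i$. Now \eqref{E:null} yields
\[\varrho^C\Delta\,(a\,d\chi/dy)^e\equiv0\quad\text{in }(\bO/\gamma)[[y]].\]

Take Gauss norms in $y$. Non-zero integers are units, so $a\,d\chi/dy$ has norm $1$. The norm of $\Delta$ is $\max_j|\partial^j\Delta(s)|\rho^j$. Finitely many derivatives $\partial^j\Delta$ generate an ideal containing a power of $z$ if the chart has an essential cusp, and containing $1$ otherwise. In the former case $|z(s)|>\rho$. So the norm of $\Delta$ is at least $\rho^C$. This proves \eqref{E:lower}, with $A$ independent of $\rho$, of $P$ and of the sequence.

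\subsubsection{Step 4: Finding the second point}
Let $u_1,\dots,u_q$ be the non-zero zeros of $\varphi$ in the disc $|u|\le\rho$. By \eqref{E:divide}, the transport of $v$ to $\exp(u_j\partial)s$ lies in $F^0$. If $F'\ne F$ at some $u_j$, then $(x,u_j)$ is a point of $\fY_1$ and \eqref{E:goal} holds. Suppose instead that $F'=F$ at every $u_j$.

Then these zeros are simple. At a multiple zero, \eqref{E:divide} shows that $\kappa$ kills $\ep_I^0$, so $\exp(u_j\partial)s$ is a cusp $b$. It is not essential, because in that case its coordinate would be $z(s)e^{u_j}\neq0$. Transport from $b$ to $s$ is therefore given by $Y_b(z(s))$, with $0<|z(s)|<1$. The Hodge flag is not horizontal, so some entry of $Y_b(z)$ that obstructs its preservation is a non-zero series in $K[[z]]$. As $|K^\times|=1$, such a series has no zero with $0<|z|<1$. This contradicts $F'=F$.

The transport matrix of $\cV$ has entries in $\bO^*[[u]]$. The entries that obstruct preservation of the flag vanish at $0,u_1,\dots,u_q$. Their derivatives at $0$ give the entries of $\kappa(s)$, so
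\[|\kappa(s)|\le\prod_j|u_j|.\]
Comparing coefficients of $u^m$ in \eqref{E:order} gives $|\varphi_1|^m\le|D|\,|\kappa(s)|^m$. Jensen's formula now yields
\[|\varphi|_\rho=|\varphi_1|\,\rho\prod_j\frac{\rho}{|u_j|}\le|D|^{1/m}\le|D|^{1/2n}<\rho^A.\]
This contradicts \eqref{E:lower} and proves Proposition~\ref{P:large}.\qed

\section{Heights and number of points}\label{S:points}

\subsection{The denominator}

\begin{prop}\label{P:den}
Let $Z$ be as in \S\ref{SS:formal} and let $\eta>0$. There are a dense open subset $Z^\circ\subset Z$ and a constant $C$ such that every split $s$ with $x_s\in Z^\circ$ satisfies
\[\log D(s)\le\eta\,h(s)+C\log2d(s).\]
\end{prop}
\begin{proof}
We compute the height of $x_s$ using the vector $v=D(s)\ep_s$. Its norm is bounded above each prime by Proposition~\ref{P:fixed}, and it is at most $1$ above almost all primes by \eqref{E:integral}. At an archimedean place the $e_j$ are orthogonal projectors for the Hodge metric, so $\ep_s$ has bounded Hodge norm. Near a cusp, the Hodge metric differs from a continuous metric on $\cW$ by at most a power of $\log|1/z|$ \cite{Sch}. Hence
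\[h_\cL(x_s)\le\log D(s)+C_1h(s).\]

Take $P$ from Corollary~\ref{C:aux}, and suppose that $P(x_s)\ne0$. By the product formula, $Mh_\cL(x_s)$ is the normalized sum of $-\log\|P(x_s)\|$ over all places. Apply Proposition~\ref{P:large} at almost all primes. At the remaining places $\|P\|$ is bounded, and Proposition~\ref{P:fixed} bounds their contribution to $\log D(s)$. After dividing by $M$ we obtain
\[\tfrac12\delta q\log D(s)\le\log D(s)+C_1h(s)+C_P\log2d(s).\]
Neither $\delta$ nor $C_1$ depends on $q$, so it suffices to take $q$ large.
\end{proof}

\subsection{The height}
Let $z$ be the coordinate at $o$.

\begin{lemma}\label{L:integral}
For split $s$, the finite places contribute $O(1)$ to $h(s)$.
\end{lemma}
\begin{proof}
Fix a finite place of $K$ with uniformizer $\varpi$, and choose $\ell\in\{3,5\}$ different from its residue characteristic. On a suitable regular model, $o$ reduces to a smooth point whose residue disc contains no other cusp and has coordinate $z'=z/\varpi^a$. The $\ell$-adic monodromy is pro-$\ell$ by (N1). By Abhyankar's lemma, its local Lie algebra at this point is spanned by two commuting elements: $N$, coming from $z'=0$, and $N'$, coming from $\varpi=0$. At almost all places, $a=0$ and $N'=0$.

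Suppose that $|z'(s)|=|\varpi|^c$ with $c>0$. The Lie algebra of inertia at $s$ contains $N'+cN$, which must kill $\ep_s$. But $N'$ is a polynomial in $N$, so $N'+cN$ has one Jordan block for all but at most one value of $c>0$. There is no exceptional value if $N'=0$. The lemma follows from \eqref{E:nokill}.
\end{proof}

\begin{lemma}\label{L:few}
There are constants $A_1,B$ such that, for every split $s$, at most $B$ embeddings $\sigma:K(s)\to\C$ send $s$ into the neighbourhood $|z|\le(2D(s))^{-A_1}$ of $o$.
\end{lemma}
\begin{proof}
We may fix $\sigma|_K$. Write $z=e^{2\pi i\tau}$ with $\tau=x+iy$, and put $D=D(s)$. The conjugates in question give distinct points $\tau$ with $0\le x<1$ and $\beta(\tau)\in D^{-1}W_\Z$. All estimates below are for bounded $x$ and large $y$.

We first show that $y\le CD$. By the $\mathrm{SL}_2$-orbit theorem \cite{Sch}, there are real operators fixing the line $\ker N$ after whose application the Hodge structures at $\tau$ converge to the standard one on $\mathrm{Sym}^{n-1}\R^2$. So a generator of $\ker N$ has all its Hodge components non-zero, and the projectors of $\beta(\tau)$ do not preserve $\ker N$. By Lemma~\ref{L:flag}, $\beta(\tau)$ is not in weight $\le0$ for the monodromy filtration. Hence one of a fixed finite set of integral linear forms of weight $\le-2$ is non-zero on it. These forms have Hodge norm $O(1/y)$, while $\beta(\tau)$ has bounded Hodge norm. Thus $1/D\le C/y$.

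By the nilpotent orbit theorem \cite{Sch}, $\beta=\beta_0+O(e^{-y})$, where $\beta_0$ is a rational function of $(x,y)$ of size $O(y^C)$. Any three coordinates of $\beta_0$ satisfy a non-zero real polynomial relation, of degree at most some fixed $e$. Consider all the vectors
\[\beta(\tau+j)=\exp(jN)\beta(\tau)\in D^{-1}W_\Z,\qquad j\in\Z,\quad0\le j\le e\dim W,\]
as $\tau$ ranges over our points.

For each triple of coordinates, form the matrix whose rows are the values at these vectors of the monomials of degree at most $e$. Take a square submatrix using every column. Its determinant is rational, with denominator dividing $D^C$. It would vanish with $\beta_0$ in place of $\beta$, so its size is at most $(2D)^C(2D)^{-A_1/2\pi}$. For large $A_1$ it is therefore zero. So for each triple there is a non-zero real polynomial $Q$ of degree at most $e$ vanishing on all the vectors.

The polynomial $t\mapsto Q(\exp(tN)\beta(\tau))$ has more zeros than its degree, so it vanishes identically. Thus all our $\beta(\tau)$ lie in
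\[\Gamma=\{w\in W_\C:Q(\exp(tN)w)=0\text{ for all $t\in\C$ and all the chosen $Q$}\}.\]
This set is stable under $\exp(\C N)$ and has dimension at most two. By Lemma~\ref{L:arc}, $\beta^{-1}(\Gamma)$ contains no arc. On the strip, $\beta$ is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. The sets $\beta^{-1}(\Gamma)$ are therefore finite. They form a definable family, so their cardinalities are bounded.
\end{proof}

The next lemma is a form of the inequality of Bombieri \cite{Bo} and D\`ebes \cite{De}. We recall its proof to make clear that the constant is independent of the number field. For the Galochkin condition, Chudnovsky's theorem and Shidlovskii's lemma, see \cite{A89}.

\begin{lemma}\label{L:G}
Let $\mathbf y\in K[[z]]^q$ be a vector of $G$-functions, linearly independent over $K(z)$, with $\mathbf y'=\mathsf A\mathbf y$ for a matrix $\mathsf A$ over $K(z)$. Suppose that $\mathbf y$ converges near the disc $|z|\le R\le1$ at every archimedean place.

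Let $L/K$ be finite, let $\alpha\in L^\times$ not be a pole of $\mathsf A$, and let $\Lambda\subset L^q$ be a subspace of dimension at most $\eta q$, where $\eta\le1/2$. Let $\Sigma$ be a set of complex embeddings of $L$ such that $|\sigma\alpha|<R$ and $\mathbf y^\sigma(\sigma\alpha)\in\Lambda\otimes_\sigma\C$ for $\sigma\in\Sigma$. Then
\[\frac1{[L:\Q]}\sum_{\sigma\in\Sigma}\log\frac1{|\sigma\alpha|}\le4\eta\,h_{\mathrm{Weil}}(\alpha)+C,\]
where $C$ depends only on $\mathbf y$ and $R$.
\end{lemma}
\begin{proof}
Let $c\ge1$ bound the degrees of a common denominator of $\mathsf A$ and of the resulting numerators. For large $k$, we seek a row vector $\mathbf p\in L[z]^q$ of degree less than $ck$. We require that, for $j<k$, the row vector expressing $(\mathbf p\cdot\mathbf y)^{(j)}/j!$ in terms of $\mathbf y$ kill $\Lambda$ at $z=\alpha$.

This imposes at most $\eta qk$ equations on $cqk$ unknowns. By Chudnovsky's theorem the system satisfies the Galochkin condition, so each equation has height at most $2ck\,h_{\mathrm{Weil}}(\alpha)+O(k)$. Siegel's lemma gives a non-zero solution of height at most $4\eta k\,h_{\mathrm{Weil}}(\alpha)+O(k)+O_L(1)$.

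The series $\mathbf p\cdot\mathbf y$ is non-zero, and by Shidlovskii's lemma it has order $O(k)$ at $0$. For $\sigma\in\Sigma$ it vanishes to order $k$ at $\sigma\alpha$. Schwarz's lemma thus improves the bound for its leading coefficient at $\sigma$ by a factor $|\sigma\alpha|^ke^{O(k)}$. Apply the product formula to that coefficient, divide by $k$, and let $k\to\infty$.
\end{proof}

\begin{prop}\label{P:height}
Every split point satisfies $h(s)\le C\log2D(s)$.
\end{prop}
\begin{proof}
Take $A_1$ large, and let $\Sigma$ be the set of embeddings in Lemma~\ref{L:few}. By Lemma~\ref{L:integral},
\begin{equation}\label{E:height}
h(s)\le C\log2D(s)+\frac1{[K(s):\Q]}\sum_{\sigma\in\Sigma}\log\frac1{|\sigma z(s)|}.
\end{equation}
We bound the last term, discarding finitely many $s$ when necessary.

Let $\cP\subset U\times\mathrm{GL}_n$ be the Zariski closure of the graph of $Y=Y_o$, and let $a$ be the dimension of its generic fibre. Since $\log z$ is transcendental over $K((z))$, the set $\cP\exp(\mathbb G_aN_o)$ is dense in the closure of the graph of $Y\exp(N_o\log z)$. That closure is a $G$-torsor over $U\cap S$, with geometrically irreducible fibres. The geometric components of the generic fibre of $\cP$ are conjugate, so each of them has this density property. The same is then true for every component $\cP'$ of $\cP_s$, for almost all $s$. Consequently,
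\begin{equation}\label{E:big}
\{\exp(tN_o)\,\mathsf p^{-1}\ep_s:\mathsf p\in\cP',\ t\in\mathbb G_a\}\quad\text{has dimension }2m_I.
\end{equation}

Let $\sigma\in\Sigma$. The isomorphism $Y(z)^{-1}g:V_\C\to\cV_o\otimes_\sigma\C$, evaluated at $\sigma s$, carries $\g$ onto the fibre at $o$ of the corresponding subbundle of $\End\cV$. It also carries $\C N$ onto $\C N_o$. The isomorphisms with these two properties form a variety over $K$. Modulo scalars its dimension is $\rk G+1$, because $N$ is a regular nilpotent element of $\g$.

Apply all these isomorphisms to the rational Betti tensor $\ep_{\sigma s}$, and let $\Omega_\sigma$ be the closure of the result. It is defined over $K$, has bounded degree, and is stable under $\exp(\mathbb G_aN_o)$. Its dimension is at most $\rk G+1<2m_I$. By \eqref{E:big}, the set
\[\cP_\sigma=\{\mathsf p\in\cP_s:\mathsf p^{-1}\ep_s\in\Omega_\sigma\}\]
has dimension less than $a$. It is defined over $K(s)$ and has bounded degree. Its complex points under $\sigma$ include the value of $Y$ at $\sigma s$.

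The monomials of degree at most $M$ in the entries of $Y$ span a $K(S)$-vector space of dimension $\gg M^a$, stable under $d/dz$. Choose a basis of monomials. Their value vectors on $\bigcup_{\sigma\in\Sigma}\cP_\sigma$ span a $K(s)$-rational subspace of dimension $O(M^{a-1})$. This estimate is uniform in $s$, because $\#\Sigma\le B$.

Multiply these monomials by a basis of $K(S)$ over $K(z)$ that is regular at $o$. The resulting vector of $G$-functions satisfies the hypotheses of Lemma~\ref{L:G}, with $\alpha=z(s)$ and $\eta=O(1/M)$. Since $h_{\mathrm{Weil}}(z(s))=O(h(s))$, a large fixed $M$ makes the last term of \eqref{E:height} at most $\frac12h(s)+C$.
\end{proof}

\subsection{The degree}

\begin{theorem}[\cite{PW}]\label{T:PW}
A set definable in an o-minimal structure and containing no semialgebraic arc has $O_\eta(H^\eta)$ rational points of multiplicative height at most $H$, for every $\eta>0$.
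\end{theorem}

\begin{prop}\label{P:degree}
For every $\eta>0$, the split points satisfy $d(s)\le C_\eta D(s)^\eta$.
\end{prop}
\begin{proof}
Cover $S(\C)$ by finitely many relatively compact discs and one strip at each cusp. On these sets $\beta$ is definable in $\R_{\mathrm{an},\exp}$, by the nilpotent orbit theorem. By Lemma~\ref{L:arc} and definable choice, its image contains no semialgebraic arc. The same lemma shows that its fibres are finite, hence of bounded size.

The height of $s$ with respect to any cusp is $O(h(s))$. So at least half of the $d(s)$ conjugates of $s$ over $K$ lie at distance at least $e^{-Ch(s)}$ from every cusp. At these conjugates, $\beta$ takes rational values of size $O(h(s)^C)$ and denominator $D(s)$. By Proposition~\ref{P:height}, these values have multiplicative height $O(D(s)^2)$. Now apply Theorem~\ref{T:PW}.
\end{proof}

\section{Finiteness}\label{S:proof}

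\begin{proof}[Proof of the Main Theorem]
Suppose that there are infinitely many split points. Infinitely many of them have the same partition $I$. Let $Z$ be a component of positive dimension of the Zariski closure of the corresponding points $x_s$. There is only one such point above each $s$, so $Z$ dominates $S$.

Let $C_0$ be the constant in Proposition~\ref{P:height}, and apply Proposition~\ref{P:den} with $\eta=1/(2C_0)$. For $x_s\in Z^\circ$ we obtain
\[\log D(s)\le C\log2d(s).\]
Proposition~\ref{P:degree}, with exponent $1/(2C)$, now shows that $D(s)$ is bounded. By Propositions~\ref{P:height} and~\ref{P:degree}, so are $h(s)$ and $d(s)$. Northcott's theorem leaves only finitely many points $x_s$ in $Z^\circ$. This contradicts their density in $Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:three}]
Apply the Main Theorem to $\VV=R^3\pi_*\Q$. At a rank two attractor point or a CM point, $H^3(X_s,\Q)$ has a non-scalar Hodge endomorphism. The Hodge conjecture for $X_s\times X_s$ makes that endomorphism algebraic.
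\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:dwork}]
The motive is the part of the primitive cohomology fixed by the diagonal symmetries of the pencil, so it is cut out by an algebraic projector. It has rank $n$, and its monodromy at $\psi=\infty$ is unipotent with one Jordan block. Its connected monodromy group is $\mathrm{Sp}_n$ for even $n$ and $\mathrm{SO}_n$ for odd $n$; see \cite{BH,K09}. The Main Theorem therefore applies when $n\ge4$. A non-zero algebraic class in the motive spans a proper submotive, so it can occur only at a split point.
\end{proof}

\end{document}
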